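# A two-dimensional vesicle cannot touch itself: global solutions for arbitrary data in Stokes and Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-dimensional vesicle is a closed inextensible curve with bending energy, immersed in a viscous incompressible fluid. We prove that it cannot touch itself in finite time. This holds for every finite-energy weak solution, with or without fluid inertia, and for any viscosity contrast. We deduce global well-posedness of the Stokes problem with equal viscosities, and global existence of embedded weak solutions of the Navier–Stokes problem. No smallness is assumed. The proof builds a geometric version of Y. Liu's gap-dependent regularization of the distance test.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Call $X\in H^2(\mathbb T;\mathbb R^2)$ a *vesicle* if it has unit speed, is injective and counterclockwise, and is not a circle. Circles are excluded because conservation of length and area allows them only rigid motions. The standard model is

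$$
\begin{gathered}
\rho(u_t+u\cdot\nabla u)-\operatorname{div}(2\mu Du)+\nabla p=\int_{\mathbb T}(\sigma X_s-X_{sss})_s\,\delta_{X(t,s)}\,ds\quad\text{in }\mathbb R^2,\\
\operatorname{div}u=0,\qquad X_t=u\circ X,\qquad |X_s|=1 .
\end{gathered}\tag{1.1}
$$

Here $\rho\ge0$ is constant and $Du$ is the symmetric gradient. The viscosity $\mu$ equals $\mu_+>0$ inside $\Gamma(t)=X(t,\mathbb T)$ and $\mu_->0$ outside. The tension $\sigma$ is an unknown Lagrange multiplier. The energy bounds the curvature in $L^2$, but it does not keep distant arcs of a large vesicle apart.

### Earlier results

For $\rho=0$ and $\mu_+=\mu_-$, García-Juárez, Kuo and Mori [6] proved local well-posedness of (1.1), building on the analysis of the tension in [9]. They studied the long-time dynamics numerically.

For related models, global results require restrictions on the data. Li [11] treats extensible curves with bending near equilibrium. Lengeler [10] treats three-dimensional vesicles near energy minimizers. For open inextensible filaments, Zhou [13] proves global existence below an energy threshold, and shows that any breakdown requires loss of the chord-arc condition.

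Unconditional large-data no-contact theorems are known for a vertically moving beam above a flat rigid wall. They are due to Grandmont and Hillairet [7] with structural damping, and to Liu [12] without it. For curved shells, solutions are known to exist up to a possible self-intersection [4]. Breit and Mensah [3] record the exclusion of self-intersection as an open problem, noting that the existing method depends heavily on the flat geometry. They exclude it with high probability after adding strong noise.

We settle the self-contact problem for the vesicle model (1.1). To my knowledge, global existence for arbitrary data was open for (1.1) both with and without inertia.

### New results

Write $(x,y)^\perp=(-y,x)$ and $\mathfrak a(u,w)=2\int\mu\,Du:Dw$. A stream function $\psi$ with compact support in $[0,T)\times\mathbb R^2$ is *admissible* if, with $w=\nabla^\perp\psi$, $f=\psi\circ X$ and $W=w\circ X$,

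$$\psi,\ f,\ W\in L^\infty_tH^2\cap H^1_tL^2,\qquad X_s\cdot W_s=0 .$$

**Definition.** A *weak solution* on a finite interval $[0,T)$ is a pair $(X,u)$ with

$$X\in L^\infty(0,T;H^2),\qquad u\in L^2(0,T;H^1_{\rm loc}),\qquad \rho u\in L^\infty(0,T;L^2_{\rm loc}),$$

such that $\operatorname{div}u=0$, $X_t=u\circ X$, $X(t)$ is a vesicle for each $t<T$, and for all admissible $\psi$

$$
\int_0^T\Big[\rho\!\int\big(\psi_t\operatorname{curl}u+(u\cdot\nabla u)\cdot w\big)+\mathfrak a(u,w)+\int_{\mathbb T}X_{ss}\cdot W_{ss}\Big]dt=\rho\!\int u_0\cdot w(0).\tag{1.2}
$$

**Theorem A (no self-contact).** Let $\rho\ge0$ and $\mu_\pm>0$. For every weak solution on a finite interval $[0,T)$, the curves $X(t)$ converge in $C^1$ to a vesicle as $t\uparrow T$. In particular

$$\inf_{t<T}\ \inf_{s\ne s'}\frac{|X(t,s)-X(t,s')|}{|s-s'|_{\mathbb T}}>0 .$$

No condition at spatial infinity is imposed, so background flows such as shear are allowed.

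**Theorem B (Stokes flow).** Let $\rho=0$, $\mu_\pm=1$, and $u\to0$ at infinity. Let $X_0$ be any vesicle in the little Hölder space $h^{2,\beta}$, $0<\beta<1$. The unique strong solution of [6] exists for all time, stays embedded, and is smooth for $t>0$.

For an immersed closed curve $Y$, put

$$V(Y)=\{w\in H^1(\mathbb R^2):\ \operatorname{div}w=0,\ Y_s\cdot(w\circ Y)_s=0\}.$$

**Theorem C (Navier–Stokes flow).** Let $\rho>0$ and $\mu_\pm>0$. Let $X_0$ be any vesicle, and let $u_0$ lie in the $L^2$-closure of $V(X_0)$. There is a pair $(X,u)$ with these data that is a weak solution on every finite interval. In particular $X(t)$ is embedded for all $t\geq 0$. For a.e. $t$,

$$\tfrac\rho2\|u(t)\|_{L^2}^2+\tfrac12\|X_{ss}(t)\|_{L^2}^2+\int_0^t\mathfrak a(u,u)\le\tfrac\rho2\|u_0\|_{L^2}^2+\tfrac12\|X_{0,ss}\|_{L^2}^2 .$$

We do not claim uniqueness in Theorem C, or a gap bound uniform as $t\to\infty$. We treat one massless vesicle, not the linearized shell model of [3].

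### Method

As in [7], we control the integral of the reciprocal gap, which is the thin-film entropy of Bernis and Friedman [2]. For a beam of height $h$, the classical test has stream function $h_x$ on the beam. Liu's key idea [12] is to replace $h_x$ by the solution of $F-\varepsilon^2h^{4/3}F_{xx}=h_x$. The time derivative of $F$ is controlled by the fluid dissipation, and the error $F-h_x$ is controlled by bending.

A vesicle has no height function, and many sliding sheets can approach each other at different rates. We replace $h_x$ by a localized tangent angle $f^0$ and solve

$$F-\Big(\frac\gamma M\,\mathcal L+M^{-4}\Big)F_{ss}=f^0 .$$

Here $\mathcal L$ is a single-layer potential on the curve, and $M$ bounds the entropy. Across a gap of width $h$, $\mathcal L$ acts on differences roughly as multiplication by $h$. The smoothing length therefore adapts to all gaps at once. In the narrowest possible gap, $h\sim M^{-3}$, it is Liu's $h^{2/3}$.

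We also need an entropy adapted to sliding sheets (Section 3), and a correction that makes the test inextensible (Lemma 2.2 and Section 5.3).

### Notation

Let $\tau=X_s=(\cos\theta,\sin\theta)$, $n=\tau^\perp$, $\kappa=\theta_s$, $v=X_t$ and $\Omega=\theta_t$, so that $v_s=\Omega n$. The trace of a test field has the form $W=f_sn+g\tau$. The constraint $\tau\cdot W_s=0$ means $g_s=\kappa f_s$, and then

$$W_s=\omega n,\qquad \omega=f_{ss}+\kappa g,\qquad \int X_{ss}\cdot W_{ss}=\int\kappa\,\omega_s.\tag{1.3}$$

We write $\|\cdot\|$ for $L^2$ norms and $\|\cdot\|_q$ for $L^q$ norms. In Sections 2–6 we fix a weak solution. Constants in $\lesssim$ may depend on it, but not on time, on the gap widths, or on $M$.

## 2. Geometry near the final time

A unit-speed curve bounded in $H^2$ is a union of boundedly many Lipschitz graphs. The trace theorem therefore gives

$$\|v\|_{H^{1/2}}+\|\Omega\|_{H^{-1/2}}\lesssim U:=\|u\|_{H^1(B)},\qquad U\in L^2(0,T).\tag{2.1}$$

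Here $B$ is a fixed disc containing the curves and all the cutoffs chosen below. By interpolation, $X\in C([0,T];H^{7/4})\subset C([0,T];C^1)$. Put $X_*=X(T)$, with image $\Gamma_*$. This is a unit-speed $H^2$ curve of total curvature $2\pi$. Its signed area equals the initial area, which is less than $\pi$. We must show that $X_*$ is injective.

**Charts.** Choose $s_0>0$ so that $\theta$ always varies by less than $1/10$ on arcs of length $2s_0$. Finitely many branches of $X_*$ pass through a given point of $\Gamma_*$. They are tangent there, because a transversal crossing would persist for $t<T$.

Take positively oriented coordinates $(x,y)$ centred at that point, with the $x$-axis tangent. Let $I_k=(-kr,kr)$ with $r\ll s_0$ small. For $t$ near $T$, the part of $\Gamma(t)$ in the square $I_3^2$ consists of graphs over $I_3$, which we call sheets:

$$a_1<\dots<a_N,\qquad |a_i|\le r/10,\qquad |a_{i,x}|\le1/10,\qquad\|a_{i,xx}\|\lesssim1 .$$

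At $t=T$ the ordering holds with $\le$.

Cover $\Gamma_*$ by finitely many of the squares $I_1^2$, indexed by $\alpha$. Choose smooth $\chi^\alpha\ge0$ supported in them, with $\sum\chi^\alpha=1$ near $\Gamma_*$. From now on $t\in(t_0,T)$, with $t_0$ close to $T$.

In each chart, for $1\le j<N$, set

$$h_j=a_{j+1}-a_j,\qquad c_j=\tfrac12(a_j+a_{j+1}),\qquad K=1+\sum_i|a_{i,xx}|.$$

Let $\mu_j$ be the viscosity in the $j$-th gap. Define

$$
S=1+\sum_{\alpha,j}\mu_j\int\chi^\alpha(x,c_j)\frac{1+c_{j,x}^2}{h_j}\,dx,\qquad
\mathcal K^2=\sum_{\alpha,j}\int_{I_1}\Big(\frac{K^2}{h_j}+\frac{h_{j,x}^4}{h_j^3}\Big)dx .
$$

The next lemma localizes estimates from [7, 12].

**Lemma 2.1.** Every gap $h=h_j$ satisfies, on $I_2$,

$$|h_x|\lesssim h^{1/3},\qquad\int_{I_2}\frac{dx}h\lesssim S,\qquad h\gtrsim S^{-3}.\tag{2.2}$$

Moreover, $\mathcal K^2\lesssim\sum_{\alpha,j}\int_{I_2}K^2/h_j$.

*Proof.* Positivity and Taylor's formula give $|h_x(x)|\,y\le h(x)+Cy^{3/2}$ for $0<y<r$. Taking $y$ to be a small multiple of $h(x)^{2/3}$ proves the first bound.

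Let $d_\Gamma(s)$ be the distance from $X(s)$ to $X(\{|s'-s|\ge s_0\})$. On sheet $i$ over $I_2$, it is comparable to $\min(1,h_{i-1},h_i)$, with nonexistent gaps omitted. Also $\chi^\alpha$ varies by $O(h_j)$ across gap $j$. Hence

$$\int_{I_2}\frac{dx}h\lesssim\int_{\mathbb T}\frac{ds}{d_\Gamma}=\sum_\alpha\int_{\mathbb T}\frac{\chi^\alpha(X)}{d_\Gamma}\,ds\lesssim S .$$

By the first bound, $h^{2/3}$ is Lipschitz. So $h\le2h(x)$ on an interval of length comparable to $h(x)^{2/3}$, which gives $h(x)^{-1/3}\lesssim S$.

Finally, for a cutoff $\phi\in C_c^\infty(I_2)$,

$$\int\phi^2\frac{h_x^4}{h^3}=\frac32\int\phi^2\frac{h_x^2h_{xx}}{h^2}+\int\phi\phi_x\frac{h_x^3}{h^2}.$$

Young's inequality and $|h_x|^3\lesssim h$ give the last claim. ∎

Theorem A thus reduces to the boundedness of $S$. The following lemma shows that even a self-touching limit curve can change its length under a smooth incompressible flow.

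**Lemma 2.2.** There is $\Phi\in C_c^\infty(\mathbb R^2)$ such that $\int\kappa\,(\Phi\circ X)_s\,ds\ge2$ for all $t$ near $T$.

*Proof.* The integral equals $\int\kappa n\cdot\nabla^\perp\Phi(X)=-\int\tau\cdot(\nabla^\perp\Phi\circ X)_s$, which is continuous under $C^1$ convergence. It suffices to show that it is nonzero at $t=T$ for some $\Phi$.

Suppose not. Then the push-forward of $\kappa n\,ds$ by $X_*$ is a gradient $\nabla p$, and $p$ is locally constant off $\Gamma_*$. In a chart put $k_i=\big(a_{i,x}/\sqrt{1+a_{i,x}^2}\big)_x$. Integration in $y$ gives

$$p=p_0+\sum_ik_i(x)\mathbf 1_{\{y>a_i(x)\}},$$

with $p_0$ constant. Set $p_j=p_0+k_1+\dots+k_j\in L^2(I_3)$, and $h_0=h_N=1$. Each $p_j$ is constant on each component of $\{h_j>0\}$.

*The function $p$ attains a maximum.* Let $p^*$ be the largest value of the $p_j$ on the finitely many components that reach an end of $I_3$. Put $q_j=(p_j-p^*)_+$, so that $q_0=q_N=0$.

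For $1\le j<N$ we have $h_{j,x}=0$ on $\{h_j=0\}$. Therefore $k_{j+1}-k_j$ vanishes a.e. on that set, and has zero integral over every interior component of $\{h_j>0\}$. On the other components $q_j=0$. Hence

$$0=-\sum_{j=1}^{N-1}\int q_j(k_{j+1}-k_j)=\sum_{i=1}^N\int(q_i-q_{i-1})(p_i-p_{i-1})\ge\sum_{i=1}^N\|q_i-q_{i-1}\|^2 .$$

So all $q_j$ vanish. Let $P$ be the largest $p^*$ over the charts. Then $p_j\le P$ a.e. in every chart, with equality on some component.

*A gap with $p=P$ cannot close.* Suppose $p_j=P$ on a component of $\{h_j>0\}$. There $k_j\ge0\ge k_{j+1}$, so the curvature vectors of the adjacent sheets point into the gap. If $1\le j<N$, then $h_j$ is positive and concave on this component. It cannot have an endpoint where $h_j=h_{j,x}=0$. So the component is all of $I_3$.

Call the side $\pm n$ at $s$ *free* if the adjacent gap at $X_*(s)$ has positive width and $p=P$ there. This does not depend on the chart. It says that, for some $\epsilon>0$, the segment $X(t,s)\pm(0,\epsilon)n(t,s)$ avoids $\Gamma(t)$ for all $t\le T$ near $T$, and that $p=P$ on the limiting segment.

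For each sign, the set of $s$ with a free side is open and closed. For one sign it is nonempty, so it equals $\mathbb T$. Thus $\kappa$ has one sign. A closed $C^1$ curve with monotone tangent angle and total curvature $2\pi$ is convex and embedded. Then $\kappa$ is the jump of $p$, which is constant. So $X_*$ is the unit circle, contradicting the area bound. ∎

We increase $t_0$ so that the conclusion of Lemma 2.2 holds on $(t_0,T)$.

## 3. The lubrication identity

In a given gap we drop the indices and write $\chi=\chi^\alpha(x,c)$. Put

$$z=\frac{y-a_j}{h},\qquad\Xi(z)=3z^2-2z^3,\qquad \mathbf t=(1,c_x),\qquad\mathbf n=\mathbf t^\perp,\qquad\Pi=\frac{\chi\,h_x}{(1+c_x^2)h}\,\Xi'(z).$$

Extend $\Pi$ by zero outside the gap, and define the matrix field

$$\mathcal A=\sum_{\alpha,j}\Pi_y\,\mathbf n\otimes\mathbf n.$$

The expression $\mathfrak a(u,\nabla^\perp\psi)$ is linear in $\nabla^2\psi$. Let $\mathfrak a[u,\mathcal A]$ be the same expression with $\mathcal A$ in place of $\nabla^2\psi$.

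**Lemma 3.1.** The function $S$ is locally absolutely continuous on $(t_0,T)$. If $M\geq 9$, then at a.e. time with $S\le M$,

$$\big|6\dot S+\mathfrak a[u,\mathcal A]\big|\lesssim\big(\mathcal K+M\sqrt{\log M}\big)U .$$

*Proof.* In one gap, let $\bar u$ and $[u]$ be the mean and the difference of the upper and lower traces. Define

$$Q=\int_{a_j}^{a_{j+1}}u_1\,dy-h\bar u_1=-\int_{a_j}^{a_{j+1}}(y-c)\,\partial_yu_1\,dy .$$

Cauchy–Schwarz in $y$ gives

$$\int\Big(\frac{|[u]|^2}h+\frac{Q^2}{h^3}\Big)dx\lesssim U^2.\tag{3.1}$$

*The derivative of $S$.* On each sheet the traces satisfy $a_t=u_2-u_1a_x$. Inextensibility gives $(u_1)_x+a_x(u_2)_x=0$, with derivatives taken along the sheet. Put $\mathsf D=\partial_t+\bar u_1\partial_x$. Using also incompressibility, we get

$$\mathsf Dh=-h\bar u_{1,x}-Q_x,\qquad\mathsf Dc=\bar u_2-\tfrac14h_x[u_1],\qquad\bar u_{1,x}+c_x\bar u_{2,x}=-\tfrac14h_x[u_2]_x .$$

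Since $\mathsf Dc_x=(\mathsf Dc)_x-\bar u_{1,x}c_x$, the density $E=(1+c_x^2)/h$ satisfies

$$E_t+(\bar u_1E)_x=\frac{1+c_x^2}{h^2}Q_x-\frac{h_x[u_2]_x+c_x(h_x[u_1])_x}{2h}.$$

These computations are valid in $L^2_tH^{-1}_x$ on compact time intervals. Indeed, the traces lie in $L^2_tH^{1/2}$, and $c_x,h_x,1/h$ lie in $L^\infty_tH^1$.

Multiply by $\chi$ and integrate by parts, noting that $|\mathsf D\chi|\lesssim|\bar u|+|[u]|$. With $\mathcal I=\int\chi(1+c_x^2)h_xQ\,h^{-3}dx$, we obtain

$$\Big|\frac d{dt}\int\chi E-2\mathcal I\Big|\lesssim\int_{I_1}\Big(\frac{K|Q|}{h^2}+|[u]|\Big(\frac Kh+\frac{h_x^2}{h^2}\Big)+\frac{|\bar u|}h\Big)dx .$$

By (3.1), all terms but the last are $\lesssim\mathcal KU$. For the last, use Hölder's inequality with exponent $q=\log M$. We have $\|v\|_q\lesssim\sqrt q\,\|v\|_{H^{1/2}}$, and (2.2) gives $\|1/h\|_{q'}\lesssim M^{1+2/q}\lesssim M$.

*The viscous term.* The contribution of the gap to $\mathfrak a[u,\mathcal A]$ is

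$$-\mu_j\iint\Pi_y\,(\mathbf t\cdot\partial_{\mathbf n}u+\mathbf n\cdot\partial_{\mathbf t}u).$$

Substitute $\partial_{\mathbf n}=(1+c_x^2)\partial_y-c_x\partial_{\mathbf t}$ and $\partial_yu_2=c_x\partial_yu_1-\partial_{\mathbf t}u_1$. The bracket becomes $(1+c_x^2)^2\partial_yu_1$ plus terms $\phi(c_x)\partial_{\mathbf t}u_k$, with $\phi$ a polynomial.

Since $\Pi$ vanishes on the boundary of the gap,

$$\iint\phi(c_x)\Pi_y\,\partial_{\mathbf t}u_k=\iint\partial_{\mathbf t}\big(\phi(c_x)\Pi\big)\,\partial_yu_k .$$

We have $\partial_{\mathbf t}z=(\frac12-z)h_x/h$, so $|\partial_{\mathbf t}(\phi\Pi)|\lesssim K/h+h_x^2/h^2$. These terms are therefore $O(\mathcal KU)$.

Finally $\int\Xi''(z)\,\partial_yu_1\,dy=12Q/h$, so the main term equals $-12\mu_j\mathcal I$. Summing over the gaps proves the lemma. ∎

## 4. Proof of Theorem A

The following proposition is proved in Sections 5 and 6.

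**Proposition 4.1.** Let $M$ be sufficiently large, and suppose $S\le M$ on $[t_1,t_2]\subset(t_0,T)$. On this interval there is a stream function $\psi$, supported in $B$, with the regularity and constraint required of an admissible test. There are also $\lambda\in H^1(t_1,t_2)$ and $0\le b\in L^\infty(t_1,t_2)$ such that, for a.e. $t$:

- **(a)** $\|\psi\|_{W^{1,4}}\lesssim M^{3/4}$;
- **(b)** $\|\nabla^2\psi-\mathcal A\|+\mathcal K\lesssim M^{1/2}b$;
- **(c)** $\int X_{ss}\cdot W_{ss}\le-\frac1{16}b^2+CM$;
- **(d)** $|\lambda_t|\lesssim M^{1/2}bU$ and $\|\psi_t-\lambda_t\Phi\|\lesssim MU$.

Test (1.2) with $\psi$ times a cutoff in time. In distributions on $(t_1,t_2)$,

$$\frac d{dt}\Big(6S-\rho\int u\cdot w\Big)=6\dot S+\mathfrak a(u,w)+\int X_{ss}\cdot W_{ss}+\rho\int\big(\psi_t\operatorname{curl}u+(u\cdot\nabla u)\cdot w\big).$$

Since $\rho\|u\|_{L^2(B)}\lesssim1$, we have $|\rho\int\Phi\operatorname{curl}u|\lesssim1$. By (a) and (d), the last term is therefore $\lesssim M^{1/2}bU+MU^2$. By Lemma 3.1, (b) and (c), the whole right-hand side is at most

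$$-\tfrac1{16}b^2+CM^{1/2}bU+CM\sqrt{\log M}\,(1+U^2)\le C'M\sqrt{\log M}\,(1+U^2).$$

Also $|\rho\int u\cdot w|\lesssim M^{3/4}$. Integrating gives

$$S(t_2)-S(t_1)\lesssim M^{3/4}+M\sqrt{\log M}\int_{t_1}^{t_2}(1+U^2)\,dt .$$

Suppose $S$ is unbounded. For large $k$, let $T_k$ be the first time after $t_0$ at which $S=2^k$. Taking $M=2^k$ yields

$$\int_{T_{k-1}}^{T_k}(1+U^2)\,dt\gtrsim k^{-1/2}.$$

The sum over $k$ diverges, contradicting (2.1). So $S$ is bounded, and $X_*$ is injective by (2.2). It is not a circle because of its area. The chord-arc bound follows from compactness of $\{X(t):t\le T\}$ in $C^1$. ∎

## 5. The regularized multiplier

Until the last step of Section 6, assume that $X$ is a smooth family of embedded unit-speed curves with $S\le2M$. We use only the geometric bounds of Section 2 and $\int\kappa(\Phi\circ X)_s\ge1$. The field $u$ may be any $H^1$ field with $u\circ X=X_t$. We extend it from $B$ to $\mathbb R^2$ with norm $\lesssim U$. The momentum equation is not used.

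### 5.1 The smoothing operator

For $\eta\in L^2(\mathbb T)$, let $Z_\eta\in H^1(\mathbb R^2)$ solve $(1-\Delta)Z_\eta=\int\eta\,\delta_X\,ds$. Put $\mathcal L\eta=Z_\eta\circ X$. The operator $\mathcal L$ is symmetric, and

$$\|Z_\eta\|_{H^1}^2=\langle\mathcal L\eta,\eta\rangle\lesssim\|\eta\|^2.$$

Independently of the gap widths,

$$\|\mathcal L\eta\|_{H^1}+\Big\|\sup_{y\in I_1}|\nabla Z_\eta|\Big\|_{L^2(I_1)}\lesssim\|\eta\|,\qquad\|Z_\eta\|_{W^{1,\infty}}\lesssim\|\eta\|^{1/2}\|\eta\|_{H^1}^{1/2}.\tag{5.1}$$

To see this, split $\eta$ into boundedly many pieces supported on short arcs. Such an arc is either away from the chart or a Lipschitz graph in its coordinates. The gradient of the fundamental solution is a multiple of the Cauchy kernel plus a bounded function.

The first bound then follows from the theorem of Calderón and Coifman–McIntosh–Meyer [5]: on a Lipschitz graph, the nontangential maximal function of the Cauchy integral is bounded on $L^2$.

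For the second, split the Cauchy integral of a density $\phi$ at distance $\epsilon\le1$. This bounds it by

$$C\big(\|\phi\|_\infty+\epsilon^{1/2}[\phi]_{C^{1/2}}+\epsilon^{-1/2}\|\phi\|\big).$$

Apply this to the pieces of $\phi=\eta e^{-i\theta}$, with $\epsilon=\|\eta\|/\|\eta\|_{H^1}$.

For a small constant $\gamma>0$, define

$$\varepsilon=\gamma/M,\qquad\ell=M^{-2},\qquad\mathcal G=\varepsilon\mathcal L+\ell^2,$$

$$\mathcal N(\eta)^2=\|\eta\|^2+\varepsilon\|\nabla^2Z_\eta\|^2_{L^2(\mathbb R^2\setminus\Gamma)}+\ell^2\|\eta_s\|^2 .$$

By (5.1), with a constant independent of $\gamma$,

$$\|Z_\eta\|_{W^{1,\infty}}\lesssim M\mathcal N(\eta).\tag{5.2}$$

**Lemma 5.1.** For a suitable fixed $\gamma$ and all smooth $\eta,\xi$,

$$\|\eta\|^2+\int\eta_s(\mathcal G\eta)_s\ge\tfrac14\mathcal N(\eta)^2,\tag{5.3}$$

$$|\langle\Omega,\eta\rangle|\lesssim M^{1/2}U\mathcal N(\eta),\qquad|\langle\dot{\mathcal L}\xi,\eta\rangle|\lesssim MU\|Z_\xi\|_{H^1}\mathcal N(\eta).\tag{5.4}$$

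*Proof.* Write $Z=Z_\eta$, and let $+$ denote the inner side of $\Gamma$. Then $\nabla Z^+-\nabla Z^-=-\eta n$, and $\Delta Z=Z$ off $\Gamma$.

Integrate $|\nabla^2Z|^2=(\Delta Z)^2-2\det\nabla^2Z$ over both sides, as in [8, Chapter 3]. By Stokes' theorem, the integral of $2\det\nabla^2Z$ over the side $\pm$ is

$$\pm\int\big(\partial_\tau Z\,(\partial_nZ^\pm)_s-\partial_nZ^\pm\,(\partial_\tau Z)_s+\kappa|\nabla Z^\pm|^2\big)ds .$$

Hence

$$\|\nabla^2Z\|^2=\|Z\|^2+2\int\eta_s(\mathcal L\eta)_s+\int\kappa\eta\,(\partial_nZ^++\partial_nZ^-).$$

By (5.2), the first and last terms on the right are $O(M\mathcal N(\eta)^2)$. The left side of (5.3) is therefore at least $(\frac12-C\gamma)\mathcal N(\eta)^2$. Fix $\gamma$ with $C\gamma\le\frac14$.

Stokes' theorem also gives

$$\langle\Omega,\eta\rangle=-\int v_s\cdot(\nabla Z^+-\nabla Z^-)=-\sum_k\int_{\mathbb R^2\setminus\Gamma}\nabla^\perp\partial_kZ\cdot\nabla u_k ,$$

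which proves the first bound in (5.4).

For the second, pull back the $H^1$ inner product by the flow of a smooth extension of $v$ and differentiate. This gives

$$\langle\dot{\mathcal L}\xi,\eta\rangle=\int2Du\,\nabla Z_\xi\cdot\nabla Z_\eta-(\operatorname{div}u)(\nabla Z_\xi\cdot\nabla Z_\eta+Z_\xi Z_\eta).$$

The tensor paired with $\nabla u$ is divergence-free off $\Gamma$, so the formula holds for every $H^1$ extension $u$. Now apply (5.2). ∎

### 5.2 Regularizing the tangent angle

On the sheets of chart $\alpha$, let $\theta^\alpha=\arctan a_{i,x}$. Set

$$f^0=\sum_\alpha\chi^\alpha(X)\,\theta^\alpha.$$

On the overlap of two charts, the difference of their angles is small and is congruent modulo $\pi$ to the angle between their axes. It is therefore a constant, independent of the sheet and of time. So in chart $\alpha$ we have $f^0=\theta^\alpha+\Theta^\alpha\circ X$, with $\Theta^\alpha$ a fixed smooth function. Consequently

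$$f^0_s=\kappa+\vartheta,\qquad\|\vartheta\|_{H^1}\lesssim1,\qquad|f^0_t-\Omega|\lesssim|v|.$$

Since $|h_x|^3\lesssim h$, the difference of $f^0$ across a gap is

$$[f^0]=\frac{h_x}{1+c_x^2}+O(h).\tag{5.5}$$

Define $F$ by

$$F-\mathcal GF_{ss}=f^0,\tag{5.6}$$

and put $\xi=F_{ss}$ and $e=\varepsilon Z_\xi$. Since $\mathcal G\ge\ell^2$, the equivalent equation $\mathcal G^{-1}F-F_{ss}=\mathcal G^{-1}f^0$ is uniquely solvable by Lax–Milgram. The solution is smooth in $(t,s)$, because $\mathcal L$ gains a derivative and depends smoothly on time.

Testing (5.6) with $-\xi$ gives $\|F_s\|^2+\langle\mathcal G\xi,\xi\rangle=\int f_s^0F_s$. Hence

$$\|F\|_{H^1}\lesssim1,\qquad\|e\|_{H^1}\lesssim M^{-1/2}.\tag{5.7}$$

Differentiating (5.6) in $s$ gives

$$\kappa=\kappa_1+\kappa_2,\qquad \kappa_1=F_s-\vartheta,\qquad \kappa_2=-(\mathcal G\xi)_s.$$

By (5.3),

$$\int\kappa\,\xi_s=-\|\xi\|^2-\int\xi_s(\mathcal G\xi)_s+\int\vartheta_s\xi\le-\tfrac18\mathcal N(\xi)^2+C.\tag{5.8}$$

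The left side is at least $-CM^2\mathcal N(\xi)$. We define $b$ by $b^2=M+\mathcal N(\xi)^2$, and conclude that

$$M^{1/2}\le b\lesssim M^2.\tag{5.9}$$

We use (5.9) freely below. From (5.1), (5.2) and interpolation,

$$\|\kappa_1\|_{H^1}\lesssim b,\qquad\|\kappa_1\|_\infty\lesssim b^{1/2},\qquad\|\kappa_2\|\lesssim b/M,\qquad\|\nabla e\|_\infty\lesssim b.\tag{5.10}$$

Lemma 2.1 now gives

$$\mathcal K^2\lesssim M(1+\|\kappa_1\|_\infty^2)+M^3\|\kappa_2\|^2\lesssim Mb^2.\tag{5.11}$$

### 5.3 Restoring inextensibility

Let $\varphi=\Phi\circ X$ and $J=(1-\ell^2\partial_s^2)^{-1}$. We seek $f$, $g$ and a number $\lambda$ with

$$f=F+J(\lambda\varphi+\ell^2\kappa g),\qquad g_s=\kappa f_s,\qquad\int g=0.\tag{5.12}$$

Since $\|(J-1)\varphi_s\|\lesssim\ell$, we have $\int\kappa J\varphi_s\ge\frac12$ for large $M$. Given $g\in L^\infty$, there is thus a unique $\lambda$ for which the first formula gives $\int\kappa f_s=0$. Map $g$ to the mean-zero primitive of $\kappa f_s$.

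The operator $\ell^2\partial_sJ$ has norm at most $\ell$ on $L^2$. So this affine map has Lipschitz constant $O(\ell)$ on $L^\infty$. Its fixed point is smooth and satisfies

$$|\lambda|+\|g\|_\infty+\|f\|_{H^1}\lesssim1 .$$

Define $W=f_sn+g\tau$ and $\omega$ as in (1.3). Using $\ell^2\partial_s^2J=J-1$, we find

$$\omega=\xi+\omega',\qquad\omega':=J(\kappa g+\lambda\varphi_{ss}),\qquad\hat f:=f-\lambda\varphi=f^0+e\circ X+\ell^2\omega.\tag{5.13}$$

We have $\|\omega'\|+\ell\|\omega'_s\|\lesssim1$. Interpolation then gives

$$
\begin{gathered}
\|W\|\lesssim1,\qquad\|W\|_\infty+\|g\|_{H^1}\lesssim b^{1/2},\qquad\|f_{ss}\|+\|\omega\|\lesssim b,\\
\|\omega\|_\infty\lesssim Mb,\qquad\|W_{ss}\|\lesssim M^2b .
\end{gathered}\tag{5.14}
$$

*Proof of (c).* Write $\kappa g+\lambda\varphi_{ss}=\kappa G+\lambda\,\tau\cdot\nabla^2\Phi(X)\tau$, where $G=g+\lambda n\cdot\nabla\Phi(X)$. The second term is bounded in $H^1$, and $\|G_s\|\lesssim b^{1/2}$. Since $\partial_sJ$ is skew-adjoint,

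$$\int\kappa\,\omega'_s=\tfrac12\int\kappa\,[\partial_sJ,G]\kappa+O(1).$$

The convolution kernel of $\partial_sJ$ is bounded by $C\ell^{-2}e^{-|y|/\ell}$. The increment $G(\cdot-y)-G$ is at most $|y|\|G_s\|$ in $L^2$, and at most $|y|^{1/2}\|G_s\|$ in $L^\infty$. Therefore

$$\|[\partial_sJ,G]\kappa\|\lesssim\|G_s\|\big(\|\kappa_1\|_\infty+\ell^{-1/2}\|\kappa_2\|\big)\lesssim b^{3/2}.$$

With (5.8), this gives $\int\kappa\omega_s\le-\frac18(b^2-M)+Cb^{3/2}$, and (c) follows.

### 5.4 Time derivatives

**Lemma 5.2.** We have

$$|\lambda_t|\lesssim M^{1/2}bU,\qquad \|\hat f_t\|\lesssim M^{1/2}U,\qquad \|W_t\|\lesssim M^4U.$$

*Proof.* Differentiating (5.6) in time gives

$$F_t-\mathcal GF_{tss}=\phi:=f^0_t+\varepsilon\dot{\mathcal L}\xi.$$

By (5.4) and (5.7), $|\langle\phi,\eta\rangle|\lesssim M^{1/2}U\mathcal N(\eta)$. Test with $F_t$ and use (5.3). Also, by symmetry of $\mathcal G$,

$$\int f^0_sF_{ts}=-\langle F-\mathcal G\xi,F_{tss}\rangle=-\langle\xi,\phi\rangle .$$

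Since $\kappa=f^0_s-\vartheta$, these two facts give

$$\mathcal N(F_t)\lesssim M^{1/2}U,\qquad\Big|\int\kappa F_{ts}\Big|\lesssim M^{1/2}bU.\tag{5.15}$$

Write $W_t=P_1n+P_2\tau$, so that $P_1=f_{st}+\Omega g$ and $P_2=g_t-\Omega f_s$. Then $(\kappa g)_t=(\Omega g)_s+\kappa P_2$. Differentiating (5.12) yields

$$P_1=F_{ts}+\lambda_tJ\varphi_s+JR_1+R_2,\qquad\partial_sP_2=\kappa P_1-\Omega\omega,\tag{5.16}$$

where $R_1=\lambda\varphi_{ts}+\Omega g$ and $R_2=\ell^2\partial_sJ(\kappa P_2)$.

Functions in $H^1$ are multipliers on $H^{-1/2}$, so $\|R_1\|_{H^{-1/2}}\lesssim b^{1/2}U$. The operator $J$ gains half a derivative with norm $O(M)$. With (5.10), this gives $\|J\kappa\|_{H^{1/2}}\lesssim\min(M,b)\le(Mb)^{1/2}$. Hence

$$\|JR_1\|\lesssim M^2U,\qquad\Big|\int\kappa JR_1\Big|\lesssim M^{1/2}bU.\tag{5.17}$$

Since $\Omega\omega=v_s\cdot W_s$, we have $(P_2+v\cdot W_s)_s=\kappa P_1+v\cdot W_{ss}$. Also $|\int P_2|=|\int\Omega f_s|\lesssim bU$. By (5.14),

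$$\|P_2\|_4\lesssim\|P_1\|+M^2bU .$$

Young's convolution inequality gives

$$\|R_2\|\lesssim\ell^{3/4}\|\kappa P_2\|_{4/3}\lesssim M^{-3/2}\|P_1\|+M^{1/2}bU .$$

Insert this in (5.16), use $\|F_{ts}\|\lesssim M^{5/2}U$, and absorb the small term:

$$\|P_1\|\lesssim|\lambda_t|+M^{5/2}U,\qquad\|R_2\|\lesssim M^{-3/2}|\lambda_t|+M^{1/2}bU.\tag{5.18}$$

Periodicity of $P_2$ requires $\int\kappa P_1=\langle\Omega,\xi\rangle+\langle\Omega,\omega'\rangle$. This is $O(M^{1/2}bU)$, by (5.4) and $\|\omega'\|_{H^{1/2}}\lesssim M$. Now substitute (5.16) for $P_1$. The coefficient of $\lambda_t$ is at least $\frac12$, so (5.15), (5.17) and (5.18) give the bound on $\lambda_t$.

It follows that $\|P_1\|+\|P_2\|_4\lesssim M^4U$, which bounds $W_t$. Finally,

$$\hat f_t=F_t+(J-1)(\lambda_t\varphi+\lambda\varphi_t)+\ell^2J\big((\Omega g)_s+\kappa P_2\big),$$

and therefore

$$\|\hat f_t\|\lesssim M^{1/2}U+\ell^2|\lambda_t|+U+\ell^{1/2}b^{1/2}U+\ell^{7/4}M^4U\lesssim M^{1/2}U.\qquad∎$$

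## 6. Extension to the fluid and proof of Proposition 4.1

**Construction.** Put $\hat W=W-\lambda\nabla^\perp\Phi(X)$, so that $\hat W\cdot n=\hat f_s$. On sheet $i$ of a chart, let $f_i(x)$ be the value of $\hat f$, and let $m_i(x)$ be the value of $-\hat W_1$.

The time derivative at fixed $x$ is the time derivative at fixed $s$ minus $v_1\partial_x$. So (5.14) and Lemma 5.2 give

$$
\begin{gathered}
\|f_i\|_{H^1}+\|m_i\|\lesssim1,\qquad\|f_{i,x}\|_\infty+\|m_i\|_\infty\lesssim b^{1/2},\qquad\|f_{i,xx}\|+\|m_{i,x}\|\lesssim b,\\
\|m_{i,x}\|_\infty\lesssim Mb,\qquad\|m_{i,xx}\|\lesssim M^2b,\\
\|a_{i,t}\|\lesssim U,\qquad\|f_{i,t}\|\lesssim MU,\qquad\|m_{i,t}\|\lesssim M^4U .
\end{gathered}\tag{6.1}
$$

In gap $j$ define

$$\Psi=f_j+q\,\Xi(z),\qquad q=f_{j+1}-f_j.$$

Set $\Psi=f_1$ below the first sheet and $\Psi=f_N$ above the last. Fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. Define

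$$d=\Big(M^2+\sum_jh_j^{-1}\Big)^{-1},\qquad\Lambda_i=m_i\,d\,\zeta\Big(\frac{y-a_i}d\Big),$$

$$\psi=\lambda\Phi+\sum_\alpha\chi^\alpha\Big(\Psi^\alpha+\sum_i\Lambda_i^\alpha\Big).$$

The layer $\Lambda_i$ vanishes near every other sheet. The function $\Psi+\sum\Lambda_i$ is $C^1$, with value $f_i$ and $y$-derivative $m_i$ on sheet $i$. These data determine its gradient there. Hence $\psi\circ X=f$ and $\nabla^\perp\psi\circ X=W$.

**The layers.** We have $d\le M^{-2}$, $|d_x|\lesssim1$, $|d_{xx}|\lesssim K+1/d$ and $|d_t|\lesssim\sum|a_{i,t}|$. Each layer has width at most $2d$. By (2.2) and (6.1),

$$
\begin{aligned}
\|\nabla^2\Lambda_i\|^2&\lesssim\int\big(d^3m_{i,xx}^2+d\,m_{i,x}^2+m_i^2/d+d\,m_i^2K^2\big)\lesssim M^2+Mb\lesssim Mb^2,\\
\|\Lambda_i\|_{W^{1,4}}^4&\lesssim\int\big(d\,m_i^4+d^5m_{i,x}^4\big)\lesssim1,\\
\|\partial_t\Lambda_i\|&\lesssim M^{-3}\|m_{i,t}\|+M^{-1}\|m_i\|_\infty U\lesssim MU .
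\end{aligned}
$$

**The gaps.** By (5.5) and (5.13),

$$q=\frac{h_x}{1+c_x^2}+q_1,\qquad q_1=O(h)+[e]+\ell^2[\omega].$$

Use $|[e]|\le h\sup_y|\nabla e|$, (5.1) and $h\gtrsim M^{-3}$. This gives

$$\int\frac{q_1^2}{h^3}\lesssim M+M^3\varepsilon^2b^2+M^9\ell^4b^2\lesssim Mb^2.\tag{6.2}$$

Next, $\ell^2\|\omega\|_\infty\lesssim M^{-1}\lesssim h^{1/3}$. So $|q|\lesssim h^{1/3}+|[e]|\lesssim M^2h$, and also $|q|\lesssim1$. With (5.7) and (5.10) we obtain

$$\frac{q^2}h\lesssim M^2,\qquad\int\frac{q^4}{h^3}\lesssim\int h^{-5/3}+\|\nabla e\|_\infty^2\|\nabla e\|^2\lesssim M^3.\tag{6.3}$$

We have $|\nabla z|\lesssim1/h$ and $|z_t|\lesssim(|a_{j,t}|+|a_{j+1,t}|)/h$. Hence (6.1) and (6.3) give

$$\|\Psi\|_{W^{1,4}}\lesssim M^{3/4},\qquad \|\Psi_t\|\lesssim MU.$$

This proves (a) and (d).

For (b), note that $\nabla z=\mathbf n/h+O(|h_x|/h)$ and $|\nabla^2z|\lesssim K/h+|h_x|/h^2$. Therefore, in a gap,

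$$\Big|\nabla^2\Psi-\frac{h_x\,\Xi''(z)}{(1+c_x^2)h^2}\,\mathbf n\otimes\mathbf n\Big|\lesssim|f_{j,xx}|+|f_{j+1,xx}|+\frac{|q_x|+K}h+\frac{h_x^2+|q_1|}{h^2}.$$

By (5.11), (6.1) and (6.2), the right side has $L^2$ norm $\lesssim M^{1/2}b$ over the gap. Outside the gaps, $\|\nabla^2\Psi\|\lesssim b$.

Replacing $\chi^\alpha(x,y)$ by $\chi^\alpha(x,c)$ in the main term costs $O(1/h)$ pointwise, hence $O(M^{1/2})$ in $L^2$. Terms with a derivative on $\chi^\alpha$ are $O(M^{3/4})$. Together with (5.11), this proves (b), and the proposition holds for smooth motions.

The same estimates bound $\psi,f,W$ in $L^\infty_tH^2\cap H^1_tL^2$, in terms of $M$ and $\|U\|_{L^2}$.

**Removing the smoothness assumption.** For the weak solution, $\theta-s\in L^\infty_tH^1$ and $\theta_t\in L^2_tH^{-1/2}$. Mollify $\theta-s$ in $(t,s)$ at scale $\nu$.

To close the resulting curve, add $\beta_1(t)\phi_1+\beta_2(t)\phi_2$ to the angle. Here $\phi_1,\phi_2$ are fixed smooth approximations of the components of the normal of $X_*$. The matrix $\int n\otimes n$ is invertible, so for $t_0$ close to $T$ the implicit function theorem supplies such $\beta_l$. They tend to zero uniformly and in $H^1(t_1,t_2)$, because $\int\tau=0$ and $\int\theta_tn=0$.

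Integrate in $s$, using the mollified mean of $X$. We obtain smooth embedded unit-speed curves $X^\nu$, bounded in $L^\infty_tH^2$, with

$$X^\nu\to X\ \text{ in }C_tH^{7/4}\cap L^2_tH^2,\qquad X_t^\nu\to X_t\ \text{ in }L^2_tH^{1/2}.$$

For small $\nu$ they satisfy the assumptions of Section 5. Moreover $X^\nu_t-u\circ X^\nu\to0$ in $L^2_tH^{1/2}$. The curves are uniformly embedded on $[t_1,t_2]$. Adding an extension of this difference to $u$ therefore gives fields $u^\nu\to u$ in $L^2_tH^1(B)$ with $u^\nu\circ X^\nu=X^\nu_t$.

Take weak limits of the corresponding $\psi^\nu,f^\nu,W^\nu,\lambda^\nu,b^\nu$. The traces and the constraint pass to the limit. The quantities $U^\nu$, $\mathcal A^\nu$, $\mathcal K^\nu$ and $X^\nu_{ss}$ converge strongly in $L^2$. Integrate (a)–(d) against nonnegative functions of time and use weak lower semicontinuity. The inequalities persist with the same constants. ∎

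## 7. Proof of Theorem B

We use the main theorem of [6] and the remarks following it. For a vesicle $X_0\in h^{2,\beta}$, there is a unique local strong solution, smooth for $t>0$. Its existence time depends only on the smoothness of the datum, its chord-arc constant, and the distance of its tangent angle from that of a circle.

Suppose the maximal time $T$ is finite. Restarting at a positive time, we may assume that the solution is smooth on $[0,T)$.

Put $\mathcal D=\|\nabla u\|^2$. The energy identity gives $\sup_t\|\kappa\|^2+\int_0^T\mathcal D<\infty$. Outside the curve, $u$ is biharmonic and tends to zero, so its mean over every circle surrounding $\Gamma$ vanishes. Poincaré's inequality then gives

$$\|v\|_{H^{1/2}}+\|\Omega\|_{H^{-1/2}}\lesssim\mathcal D^{1/2}.$$

Hence the curve stays in a bounded set, $u\in L^2(0,T;H^1_{\rm loc})$, and Theorem A applies. The curves $X(t)$, $t\le T$, form a $C^1$-compact family of vesicles bounded in $H^2$. It remains to bound $\|\kappa_s\|$.

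For any vesicle,

$$X_{1,s},\quad X_{2,s},\quad X\cdot X_s\quad\text{are linearly independent},\tag{7.1}$$

since a linear relation integrates to the equation of a line or a circle.

Write $\mathcal T=\sigma\tau-X_{sss}=\Sigma\tau-\kappa_sn$, where $\Sigma=\sigma+\kappa^2$. We claim that

$$\|\mathcal T\|\lesssim1+\mathcal D^{1/2},\qquad\|\mathcal T_s\|\lesssim\|\Omega\|+\|\mathcal T\|.\tag{7.2}$$

Every mean-zero $W\in H^1(\mathbb T)$ with $\int W\cdot n=0$ has a compactly supported divergence-free extension with $H^1$ norm $\lesssim\|W_s\|$. Testing (1.1) with it gives $|\int\mathcal T\cdot W_s|\lesssim\mathcal D^{1/2}\|W_s\|$. These $W_s$ fill the orthogonal complement of the constants and of $X^\perp$. Therefore

$$\mathcal T=c_0+c_1X^\perp+O_{L^2}(\mathcal D^{1/2}),\qquad c_0\in\mathbb R^2,\ c_1\in\mathbb R.$$

But $\mathcal T\cdot n=-\kappa_s$ is bounded in $H^{-1}$. By (7.1) and compactness of the family, $|c_0|+|c_1|\lesssim1+\mathcal D^{1/2}$. This proves the first bound in (7.2).

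Let $\mathsf G$ be the Stokeslet, so that $v=\int\mathsf G(X(s)-X(s'))\mathcal T_s(s')\,ds'$. As in [6],

$$v_s=-\tfrac14\mathcal H\mathcal T_s+\mathcal R\mathcal T_s,$$

with $\mathcal H$ the Hilbert transform. By the $C^{1,1/2}$ and chord-arc bounds, the kernel of $\mathcal R$ is $O(|s-s'|^{-1/2})$. It is jointly continuous in $(t,s,s')$ off the diagonal. So the operators $\mathcal R(t)$, $t\le T$, form a norm-compact family of compact operators on $L^2$. Hence

$$\|\mathcal R\mathcal T_s\|\le\tfrac18\|\mathcal T_s\|+C\|\mathcal T\|,$$

which gives the second bound in (7.2).

Now differentiate

$$\mathcal D=\iint\mathcal T_s(s)\cdot\mathsf G(X(s)-X(s'))\,\mathcal T_s(s')\,ds\,ds'$$

in time. The time derivative of the kernel is $O(|v(s)-v(s')|/|s-s'|)$, whose Hilbert–Schmidt norm is $\lesssim\|v\|_{H^{1/2}}$. Also

$$\int\mathcal T_{st}\cdot v=-\int\Omega\,\mathcal T_t\cdot n=-\|\Omega_s\|^2-\int\Sigma\,\Omega^2.$$

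Consequently

$$\dot{\mathcal D}+2\|\Omega_s\|^2\le C\|\mathcal T\|\|\Omega\|_4^2+C\mathcal D^{1/2}\|\mathcal T_s\|^2 .$$

Interpolation gives $\|\Omega\|_4^2\lesssim\|\Omega\|_{H^{1/4}}^2\lesssim\mathcal D^{1/2}\|\Omega_s\|+\mathcal D$. With (7.2) and Young's inequality,

$$\dot{\mathcal D}\le C(1+\mathcal D)^2.$$

Since $\mathcal D\in L^1(0,T)$, Gronwall's inequality bounds $\mathcal D$. By (7.2), $X(t)$ is then bounded in $H^3\subset C^{2,1/2}$. The local theory with exponent $1/4$ extends the solution past $T$, a contradiction. ∎

## 8. Proof of Theorem C

### The scheme

We linearize the constraint at each time step, following Bartels [1]. Let $\delta>0$ be the step size. Put $X^0=X_0$. Choose divergence-free $u^0\in H^1$ with $u^0\to u_0$ in $L^2$ and $\delta\|u^0\|_{H^1}^2\to0$.

Let $V^k=\{w\in V(X^k):w\circ X^k\in H^2\}$. Find $u^{k+1}\in V^k$ such that, with $X^{k+1}=X^k+\delta\,u^{k+1}\circ X^k$,

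$$\rho\int\Big(\frac{u^{k+1}-u^k}\delta+u^k\cdot\nabla u^{k+1}\Big)\cdot w+\mathfrak a^k(u^{k+1},w)+\int X^{k+1}_{ss}\cdot(w\circ X^k)_{ss}=0\tag{8.1}$$

for all $w\in V^k$. In $\mathfrak a^k$, the viscosity is $\mu_+$ where $X^k$ has nonzero winding number, and $\mu_-$ elsewhere. Korn's inequality and Lax–Milgram solve (8.1) whether or not $X^k$ is embedded.

Taking $w=u^{k+1}$ gives the discrete energy inequality, together with

$$\sum_k\big(\|u^{k+1}-u^k\|^2+\|X^{k+1}_{ss}-X^k_{ss}\|^2\big)\le C.\tag{8.2}$$

The constraint gives $|X^{k+1}_s|^2=|X^k_s|^2+|X^{k+1}_s-X^k_s|^2$. Thus $|X^k_s|\ge1$, and the trace inequalities hold uniformly. On bounded time intervals this yields $\sum\|X^{k+1}-X^k\|^2\lesssim\delta$. Interpolating with (8.2),

$$0\le|X^k_s|^2-1\le\sum_l\|X_s^{l+1}-X^l_s\|_\infty^2\lesssim\delta^{1/4}.$$

Let $X^\delta$ be the piecewise affine interpolant, and let $u^\delta=u^{k+1}$ on $(k\delta,(k+1)\delta]$. Along a subsequence, on every bounded interval, $X^\delta\to X$ in $C_tH^{7/4}$ and $u^\delta\rightharpoonup u$ in $L^2_tH^1$. The limit satisfies $|X_s|=1$, $X_t=u\circ X$, and the energy inequality.

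Let $T>0$ be the first time at which $X$ is not embedded, if there is one, and $T=\infty$ otherwise. Area is conserved, so $X(t)$ is a vesicle for $t<T$. We show that (1.2) holds on $[0,T)$. Theorem A then forces $T=\infty$.

### Adapting the tests

By a partition of unity in time, it suffices to consider an admissible $\psi$ supported in a short interval. On this interval, use fixed charts with a single sheet $a$ each, and cutoffs $\chi^\alpha$ as before. Write $W_s=\omega X_s^\perp$. Let $Y$ be any curve that is bounded in $H^2$ and $C^1$-close to $X(t)$.

By (7.1), there are fixed smooth $\phi_1,\phi_2,\phi_3$ and unique $\beta_l=\beta_l(t,Y)$ such that

$$\omega^Y=\omega+\sum_l\beta_l\phi_l$$

is orthogonal to $Y_{1,s}$, $Y_{2,s}$ and $Y\cdot Y_s$. These are exactly the conditions under which

$$W^Y_s=\omega^YY_s^\perp,\qquad f^Y_s=W^Y\cdot Y_s^\perp\tag{8.3}$$

have periodic solutions. Give $W^Y$ and $f^Y$ the means of $W$ and $f$. They are bounded in $H^2$. As $\|Y-X(t)\|_{C^1}\to0$, they converge uniformly to $W$ and $f$, and $\beta_l\to0$.

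Since $H^1$ functions are multipliers on $H^{-1}$, along any path $Y(t)$ we have

$$\|\partial_tW^Y\|+\|\partial_tf^Y\|\lesssim A:=\|Y_t\|+\|X_t\|+\|W_t\|+\|f_t\|.$$

In a chart, let $a^Y$ be the graph of $Y$. Regard $f$, $m=-W_1$, $f^Y$ and $m^Y=-W^Y_1$ as functions of $x$. A tilde denotes evaluation at $(x,y+a-a^Y)$. Define

$$\mathcal Z=\tilde\psi-\psi+f^Y-f+(y-a^Y)(m^Y-m),$$

$$\Upsilon(t,Y)=\sum_\alpha\chi^\alpha\,\zeta_0\Big(\frac{y-a^Y}\nu\Big)\mathcal Z^\alpha ,$$

where $\zeta_0\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $\nabla^\perp(\psi+\Upsilon)\circ Y=W^Y$.

We use this for $Y=X^\delta(t')$ with $|t'-t|\le2\delta$. The functions $\mathcal Z$ are bounded in $H^2$ and tend uniformly to zero. Let $\nu=\nu(\delta)\to0$ so slowly that

$$\nu^{-2}\big(\|\mathcal Z\|_{H^1}+\|\mathcal Z\|_\infty+\|a-a^Y\|_\infty\big)\to0$$

uniformly. Terms with derivatives on the cutoffs are then negligible. For the other terms,

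$$
\begin{aligned}
|\nabla^2\mathcal Z|&\lesssim|\nabla^2\psi|+|\widetilde{\nabla^2\psi}|+A_1(x)\big(1+|\widetilde{\nabla\psi}|\big),\\
|\partial_t\mathcal Z|&\lesssim|\psi_t|+|\widetilde{\psi_t}|+A_2(x)\big(1+|\widetilde{\nabla\psi}|\big),
\end{aligned}
$$

with $\|A_1\|\lesssim1$ and $\|A_2\|\lesssim A$.

These are integrated only over the shrinking strip $|y-a|\le2\nu$. On each vertical section of the strip, the $L^4$ trace inequality gives $\int(1+|\nabla\psi|^2)\,dy\lesssim\nu^{1/2}$. By dominated convergence,

$$\|\Upsilon\|_{H^2}+\Big\|\frac d{dt}\Upsilon(t,Y(t))\Big\|\le\varpi_\delta(t)+o(1)\|Y_t\|,\qquad\varpi_\delta\to0\text{ in }L^2_t.\tag{8.4}$$

Also, $\Upsilon$ is bounded in $H^2$ and tends to zero in $H^1$, uniformly in time.

Set $\psi^\delta(t)=\psi(t)+\Upsilon(t,X^k)$ on $(k\delta,(k+1)\delta]$. Then $w^\delta=\nabla^\perp\psi^\delta\in V^k$. Applying (8.4) along the segment from $X^k$ to $X^{k+1}$ gives

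$$\psi^\delta\to\psi\ \text{ in }L^2_tH^2\cap L^\infty_tH^1,\qquad\frac{\psi^\delta(\cdot+\delta)-\psi^\delta}\delta\to\psi_t\ \text{ in }L^2_tL^2.\tag{8.5}$$

### Strong convergence of the velocity

By (8.1) and (8.5), the bounded functions $t\mapsto\int u^\delta\cdot w^\delta$ have $\delta$-difference quotients bounded in $L^1_t$. Their oscillation on a single step tends to zero, since $w\in C_tL^2$. They are therefore precompact in $L^1_t$. Hence

$$\int(u^\delta-u)\cdot w\to0\quad\text{in }L^1_t,\ \text{ for every admissible }\psi.\tag{8.6}$$

There is a countable family of admissible tests whose values span an $L^2$-dense subspace of $V(X(t))$ for every $t<T$. To construct it, multiply two kinds of stream functions by cutoffs in time:

1. fixed smooth functions supported off the curve;
2. the extensions $\sum\chi^\alpha\big(f+(y-a)m\big)$, where $f$ and $W$ are generated by (8.3) with $Y=X(t)$, from a trigonometric polynomial $\omega$ with rational coefficients and from rational means.

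To check density, let $\nabla^\perp\Psi\in V(X(t))$. Its function $\omega\in H^{-1/2}$ satisfies the three orthogonality conditions. So the second kind approximates $\Psi\circ X$ in $H^1(\mathbb T)$. The first kind is dense, in the Dirichlet norm, among functions vanishing on $\Gamma(t)$.

Along a subsequence, (8.6) holds at a.e. $t$ for this whole family. At such a time, every weak $H^1$ limit point of $u^\delta(t)$ lies in $V(X(t))$, and so equals $u(t)$. By Rellich's theorem, for every disc $B$ and every $\epsilon>0$,

$$\big(\|u^\delta-u\|_{L^2(B)}^2-\epsilon\|u^\delta\|_{H^1}^2\big)_+\to0\quad\text{for a.e. }t<T.$$

Apply dominated convergence and then let $\epsilon\to0$. This gives $u^\delta\to u$ in $L^2_tL^2_{\rm loc}$. By (8.2) and interpolation, $u^\delta(\cdot-\delta)\to u$ in $L^2_tL^4_{\rm loc}$.

### The limit

Test (8.1) with $w^\delta(t)$, integrate in time, and move the difference quotient onto $\psi^\delta$. The fluid terms and the initial term converge by (8.5), the strong convergence just proved, and a.e. convergence of the viscosity.

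With $Y=X^k$, the elastic term is

$$\int\omega_s^Y\,X^{k+1}_{ss}\cdot Y_s^\perp+\int\omega^Y\,(X^{k+1}_{ss}-X^k_{ss})\cdot Y_{ss}^\perp .$$

After integration in time, the second part vanishes in the limit by (8.2). The first converges to $\iint\kappa\,\omega_s=\iint X_{ss}\cdot W_{ss}$.

Thus (1.2) holds on $[0,T)$. By Theorem A, $T=\infty$. ∎
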